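# Canonical embedded and non-embedded resolution of singularities for excellent threefolds of small multiplicity

Claude

*Autonomous unpublished manuscript*

**Contents**

0. Introduction
1. Basic invariants and permissible blow-ups
2. Elimination problems
3. Marked ideals on regular threefolds
4. The elimination theorem and the strategy of its proof
5. Proof in the case $\bar e_x(X)=3$, I: adapted points and thick slices
6. Proof in the case $\bar e_x(X)=3$, II: presentations modulo a divisor
7. Proof in the case $\bar e_x(X)=3$, III: a bound for the exceptional divisors

## 0 Introduction

Cossart, Jannsen and Saito [CJS] proved three theorems on the resolution of excellent surfaces. We extend all three to dimension three, under a bound on the multiplicities. Mixed characteristic, imperfect residue fields and arbitrary embedding dimension are allowed.

Call a reduced excellent noetherian scheme $X$ of dimension at most three **tame** if the following holds at every singular point $x$ with $\dim\mathcal O_{X,x}=3$: the characteristic of $k(x)$ is zero, or it is odd and larger than the multiplicity of $X$ at $x$. Nothing is required at other points, so every reduced excellent surface is tame. The word "odd" is redundant where $X$ is equidimensional.

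**Theorem 0.1** (Canonical controlled resolution). *A tame scheme $X$ has a canonical finite sequence of blow-ups*
$$X_n\to\dots\to X_1\to X_0=X$$
*with $X_n$ regular. Each center is permissible and lies in a maximal Hilbert–Samuel stratum of the singular locus. Up to blow-ups with empty center, the sequence commutes with all regular morphisms between tame schemes.*

Such morphisms include automorphisms, localizations, étale morphisms and completions. Blowing up an ambient scheme in the same centers gives the next statement.

**Theorem 0.2** (Canonical embedded resolution). *Let $X$ be a tame closed subscheme of a regular excellent scheme $Z$. There is a canonical projective morphism $Z'\to Z$, an isomorphism outside $X_{\rm sing}$, such that $Z'$ and the strict transform of $X$ are regular. It commutes with regular morphisms $Z^*\to Z$ for which $X\times_ZZ^*$ is tame.*

**Theorem 0.3** (Canonical embedded resolution with boundary). *Let moreover $B\subset Z$ be a simple normal crossings divisor containing no irreducible component of $X$. There is a canonical finite sequence of blow-ups $Z_n\to\dots\to Z_0=Z$, functorial in the same sense, with the following properties. Write $X_i$ for the strict transform of $X$, and $B_i$ for the union of the strict transform of $B$ and the exceptional divisors.*

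1. *Each center is permissible in $X_i$, is normal crossing with $B_i$, and lies over $X_{\rm sing}\cup(X\cap B)$.*
2. *$X_n$ is regular and transversal to the simple normal crossings divisor $B_n$.*

Taking $B=\emptyset$ and then blowing up $X_n$, we obtain:

**Corollary 0.4.** *Let $X$ be a nowhere dense tame closed subscheme of a regular excellent scheme $Z$. There is a sequence of blow-ups in regular centers over $X$ after which the reduced preimage of $X$ is a simple normal crossings divisor.*

This applies, for example, to every reduced relative hypersurface of degree $n\ge2$ in $\mathbb P^3$ over $\mathbb Z[1/n!]$.

We now compare with earlier work. Over an algebraically closed field, Abhyankar [Ab] treated multiplicities smaller than $p$ by Tschirnhaus transformations, and deduced birational resolution of threefolds for $p>5$; see also [Cu]. Over a perfect field our theorems are what this method leads one to expect. The main difficulty lies in mixed characteristic.

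The closest result there is due to Cossart and Piltant [CP2]. They prove local uniformization of rank one valuations, by locally permissible blow-ups, for three-dimensional hypersurfaces of multiplicity less than $p$. Our result is global and functorial, allows a boundary, and is not restricted to hypersurfaces. In [CP3] they resolve all reduced separated quasi-excellent threefolds. That resolution is not asserted to be embedded or functorial, and it is not a composition of permissible blow-ups; see [CP3, Remark 1.4]. Principalization on regular threefolds is found in [CP1] and, in the excellent case, in [CPS]. The recent texts [PS] and [Ti] concern higher dimensions in positive characteristic; we have not checked them. The only resolution theorem used below is that of [CJS].

We do not prove Theorem 0.1 without the tameness hypothesis. For an arbitrary reduced excellent threefold, our procedure runs until it reaches a regular scheme or meets, in the largest stratum, a point $x$ with three-dimensional local ring of one of two kinds (Theorem 4.1). Write $\bar e_x(X)$ for the dimension of the geometric directrix. Then either $\bar e_x(X)=3$ and the residue characteristic divides the multiplicity, or $\bar e_x(X)\le2$ and the residue characteristic is two.

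The proof goes as follows. Points with $\bar e_x(X)\le2$ are covered by [CJS]. If $\bar e_x(X)=3$ and $X$ contains a field, the completion of $X$ at $x$ is finite and flat over a regular scheme, and the stratum can be read off from the multiplication table. This is a Hilbert–Samuel version of Villamayor's description of the multiplicity by finite projections [Vi].

In mixed characteristic we have such a projection only modulo an exceptional divisor $\Delta$. It controls the blow-ups for a limited time, which suffices to use up a fixed fraction of $\Delta$, except for a bounded remainder. We remove the remainder by applying [CJS] to non-reduced surfaces in $X$, and then start again with a new projection. A valuation argument shows that only a bounded multiple of $\Delta$ can ever be used up, so finitely many rounds suffice.

Section 1 recalls the invariants. Section 2 states the result from [CJS] that we need. It also globalizes local constructions by induction on codimension, following Temkin [Te]. Section 3 treats marked ideals by the familiar scheme from characteristic zero ([EV], [Ko]), with [CJS] in place of maximal contact. Section 4 reduces the main theorems to three key theorems, which are proved in Sections 5 to 7.

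*Conventions.* All schemes are noetherian and excellent. Closed subsets carry the reduced structure. Numbers in references to [CJS] are those of the arXiv version.

## 1 Basic invariants and permissible blow-ups

For a local ring $(A,\mathfrak m)$ put $P_A=\sum_n\dim(\mathfrak m^n/\mathfrak m^{n+1})z^n$. For $x\in X$ let $\psi(x)$ be the least dimension of an irreducible component of $\operatorname{Spec}\mathcal O_{X,x}$, and put
$$H_X(x)=(1-z)^{\psi(x)}P_{\mathcal O_{X,x}},\qquad X(\nu)=\{x\mid H_X(x)=\nu\}.$$
Write $H\le H'$ if $(H'-H)/(1-z)^4$ has non-negative coefficients. For schemes of dimension at most four, this is the Hilbert–Samuel function of [CJS, 1.28], written as a series. The lexicographic order on coefficients refines $\le$. We use the following facts.

**(1.1)** $H_X$ is upper semicontinuous, takes finitely many values, and is compatible with regular morphisms. It equals $1$ exactly at regular points [CJS, 1.31, 1.33, 1.36, 1.37].

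**(1.2)** A nowhere dense regular closed subscheme $D$ on which $H_X$ is locally constant is permissible [CJS, 2.3]. Let $I\subset A=\mathcal O_{X,x}$ be its ideal. Then $\operatorname{gr}_{\mathfrak m}A$ is a polynomial ring over $\operatorname{gr}_IA\otimes k(x)$ in lifts of regular parameters of $A/I$. If $A=R/J$ with $R$ regular, then $J$ has a standard base whose elements have the same order along $D$ as at $x$ [CJS, 2.2].

**(1.3)** Let $x'$ lie over $x$ in a permissible blow-up $X'\to X$, and let $\tau=\operatorname{trdeg}k(x')/k(x)$. Then $P_{\mathcal O_{x'}}/(1-z)^\tau\le P_{\mathcal O_x}$ coefficientwise, and $H_{X'}(x')\le H_X(x)$. Equality in one is equivalent to equality in the other, and $x'$ is then called *near* to $x$. In that case $\bar e_{x'}\le\bar e_x-\tau$ [CJS, 2.10]. If moreover $x$ lies on the center, $\dim X\le3$ and $\operatorname{char}k(x)\ne2$, then $\tau\le\bar e_x-1$ [CJS, 2.14].

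**(1.4)** Along a sequence of permissible blow-ups, the lexicographically largest value of $H$ cannot drop infinitely often. This follows from (1.3) and [CJS, 1.15].

**(1.5)** For $a\in\mathfrak m$ one has $P_A\le P_{A/a}/(1-z)$ coefficientwise. Equality holds exactly when the class of $a$ in $\mathfrak m/\mathfrak m^2$ is a non-zero-divisor of $\operatorname{gr}A$, and then $\operatorname{gr}(A/a)$ is the quotient by this class. Both statements follow from Singh's formula
$$\ell(A/(a,\mathfrak m^{n+1}))=\ell(\mathfrak m^n/\mathfrak m^{n+1})+\ell((\mathfrak m^{n+1}:a)/\mathfrak m^n).$$

A *boundary* on $X$ is a finite family of locally principal closed subschemes, called its *members*. A regular subscheme $D$ is *normal crossing* (n.c.) with it if the following holds at each point of $D$: the equations of the members which pass through the point and do not contain $D$ there form part of a regular system of parameters of $D$.

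Blow up $D$, and let $u$ be a local equation of the exceptional divisor. A member with equation $f$ is transformed into $f/u$ over the components of $D$ which it contains, and into $f$ elsewhere. The exceptional divisor is added as a new member. These notions commute with regular base change and with taking traces on closed subschemes [CJS, 4.8, 4.21, 4.36].

## 2 Elimination problems

**Definition 2.1.** Let $X_0$ be a scheme with boundary. An *elimination problem* consists of a nowhere dense closed subset $\Sigma_0\subset X_0$ and a law for transforming it. Whenever $X_{i+1}\to X_i$ blows up a regular center in $\Sigma_i$ which is n.c. with the boundary, the law gives a closed subset $\Sigma_{i+1}$. We require that $\Sigma_{i+1}$ maps into $\Sigma_i$, that it is the full preimage outside the exceptional divisor, and that $H_{X_i}$ is locally constant on $\Sigma_i$ for all $i$.

Such sequences of blow-ups are called *admissible*, and $\Sigma_i$ is the *locus*. A *solution* is a finite admissible sequence ending with empty locus.

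Admissible centers are permissible by (1.2). All problems below commute with regular base change. A construction is *functorial* if it commutes with regular morphisms between schemes to which it applies, once blow-ups with empty center are deleted. When a construction starts, the existing members and their later transforms are called *old*. The other members are *new*.

**Rule 2.2.** Suppose that all loci have dimension at most one. Let $m$ be the largest number of old members through a point of the locus. Let $\Sigma_i^{(m)}$ be the set of points of $\Sigma_i$ lying on $m$ old members.

Give its irreducible components the label $0$ at the start. After the $n$-th blow-up, a component which maps onto a component of the preceding stage keeps the label of that component. All other components get the label $n$.

* (R1) Repeatedly blow up the points where the strict transform of the one-dimensional part of the initial set $\Sigma^{(m)}$ is singular or not n.c. with the boundary.
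* (R2) Then repeatedly blow up the union of the components with the smallest label.

When $\Sigma_i^{(m)}$ is empty, go on to the next smaller value of $m$.

Phase (R1) is finite. Indeed, point blow-ups resolve an excellent curve, and on a regular curve each of them lowers the positive orders of the traces of the members by one.

The rule looks only at the reduced schemes $\Sigma_i$, the maps between them, and the traces of the members. Regular base change respects components, domination, regularity and normal crossings. So the rule is functorial. For the same reason, whether it gives a solution can be tested after a regular base change whose image contains $\Sigma_0$.

**Theorem 2.3** (Cossart–Jannsen–Saito). *Rule 2.2 gives a solution on a scheme $Y$ with boundary in each of the following cases.*

* *(a) $\dim Y\le2$ and $\Sigma_i=Y_i(\mu)$, where $\mu$ is a maximal value of $H_Y$ and $Y(\mu)$ is nowhere dense.*
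* *(b) $\dim Y=3$ and $\Sigma_i=Y_i(\mu)$, with $\mu$ maximal. All $\Sigma_i$ have dimension at most one, and all points of $\Sigma_0$ have $\bar e\le2$ and residue characteristic different from two.*
* *(c) $Y$ is regular of dimension at most two, the members are divisors, and $\Sigma_i$ is the union of the old members.*

This is [CJS, Theorem 5.28], applied to the pairs $(\mu,m)$ for decreasing $m$, with all members old at the start. Hypothesis (4e) of that theorem, with $e=2$, is vacuous at the start. It persists at near points by [CJS, 4.28], applied to the new members alone.

In place of (R1), [CJS] use their canonical resolution of the curve. Their proof (Steps 5 to 9) uses only that this phase blows up non-isolated closed points of the curve and makes it regular and n.c. Thus it applies to (R1).

We need a resolution of surfaces which leaves the whole normal crossings locus untouched.

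**Proposition 2.4.** *Let $Y$ be reduced of dimension at most two, with a boundary. Let $F$ be the closed set where $Y$ is singular or not n.c. with the boundary. There is a functorial sequence of blow-ups, with permissible n.c. centers over $F$, after which $Y$ is regular and n.c. with the boundary.*

**Proof.** Apply Theorem 2.3(a) repeatedly to the lexicographically largest value of $H_Y$. By (1.4) this makes $Y$ regular. From now on $F$ denotes the preimage of the original set, and on each component of $Y$ we ignore the members containing that component.

Let $\Gamma$ be the closure of the part of the boundary outside $F$. Blow up all points of $\Gamma\cap F$ at which $\Gamma$ and $F$ are not regular curves crossing transversally, and repeat. This stops, by embedded resolution of curves.

Now write each member as $B=B^h+B^v$, with $B^v$ supported on $F$ and $\sum B^h=\Gamma$. Apply Theorem 2.3(c) to the boundary $(B^v)$. Near a point of $\Gamma\cap F$ all $B^v$ are multiples of the curve $F$, so the only center which occurs there is $F$. Hence the centers are n.c. with the full boundary, and $B$ transforms into $B^h$ plus the transform of $B^v$.

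At the end the old members are the $B^h$. The new members form a simple normal crossings divisor over $F$ which is transversal to $\Gamma$. ∎

Let $D\subset\Sigma_i$ be closed of dimension at most two. To *resolve and blow up* $D$ means to blow up $X_i$ in the centers given by Proposition 2.4 for $D$, and then to blow up the final strict transform of $D$. This is an admissible sequence.

**Proposition 2.5.** *Consider an elimination problem on $X$, with $\dim X\le3$. Let $X^*\to X$ be a regular morphism whose image contains $\Sigma_0$, with $\dim X^*\le3$. Let $Y\subset X^*$ be an effective Cartier divisor with $H_Y\le\mu$. Assume that, along every admissible sequence, the preimage of $\Sigma_i$ is $Y_i(\mu)$, where $Y_i$ is the iterated blow-up of $Y$.*

*Then a functorial solution is obtained by resolving and blowing up the union of the codimension one components of $\Sigma_0$, and then following Rule 2.2.*

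**Proof.** The first step removes the components of $Y$ contained in $Y(\mu)$, because the blow-up of a nilpotent ideal is empty. Afterwards $Y_i(\mu)$ is nowhere dense in $Y_i$, and Theorem 2.3(a) applies. ∎

Note that this solution does not depend on $X^*$ or $Y$.

**Proposition 2.6.** *Consider an elimination problem on $X$, with $\dim X\le3$. Suppose that a solution over $\operatorname{Spec}\mathcal O_{X,\eta}$ is given whenever, after an admissible sequence, the part of the locus over $\operatorname{Spec}\mathcal O_{X,\eta}$ is non-empty and lies over $\eta$. It may depend on the blow-ups already made over this local scheme. Suppose these local solutions commute with regular local homomorphisms between rings of the same dimension. Then the problem has a functorial solution.*

**Proof.** For $c=0,1,2,3$ in turn, assume that all points in the image of the locus in $X$ have local rings of dimension at least $c$. The points $\eta$ of the image with $\dim\mathcal O_{X,\eta}=c$ are generic points of it, so there are finitely many.

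Take the closure of the union of the first centers of their local solutions. Resolve it and blow it up. By Proposition 2.4, over each $\operatorname{Spec}\mathcal O_{X,\eta}$ this performs exactly the first blow-up of the local solution. Do the same with the second centers, and so on. In the end these points $\eta$ have left the image.

Under a regular morphism, the points treated in step $c$ upstairs are the generic points of the fibres over the points $\eta$. The corresponding maps of local schemes are surjective, so no local center becomes empty. Hence the construction is functorial. ∎

## 3 Marked ideals on regular threefolds

Let $W$ be regular. A *marked ideal* $(\mathcal I,b)$ has the singular locus $\operatorname{Sing}(\mathcal I,b)=\{\operatorname{ord}\mathcal I\ge b\}$. Under the blow-up of a regular center in this locus it is transformed into $(u^{-b}\mathcal I,b)$.

Suppose that $W$ has a boundary. For $m\geq 0$ put
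$$\mathcal I_m=\mathcal I+\prod_{S}\Big(\sum_{B\in S}\mathcal I_B\Big)^b,\qquad\delta_m=\operatorname{ord}(\mathcal I_m)/b,$$
where $S$ runs through the subfamilies of $m$ old members.

**Proposition 3.1.** *Let $W$ be regular of dimension at most three, with a boundary.*

* *(a) If $\mathcal I$ is non-zero on every component of $W$, the problem $\Sigma_i=\operatorname{Sing}(\mathcal I_{(i)},b)$, with $\mathcal I_{(i)}$ the $i$-th transform, has a functorial solution. Its centers are determined by the reduced schemes $\Sigma_i$ and the maps between them, the traces of the members, the codimensions of the points of $\Sigma_i$, and the functions $\delta_m$ on $\Sigma_i^{(m)}$.*
* *(b) If the members are divisors, the problem whose locus is the union of the old members has a functorial solution. After it the boundary is a simple normal crossings divisor.*

**Proof.** *Step 1.* In case (b) put $(\mathcal I,b)=(0,1)$. Let $m$ be the largest number of old members through a point of the locus; in case (b) we stop when $m=0$. Then $\Sigma^{(m)}=\operatorname{Sing}(\mathcal I_m,b)$, and $\mathcal I_m$ commutes with blow-ups in this set. It suffices to eliminate this set.

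Any center in it is locally contained in all old members which it meets. The new members always form a simple normal crossings divisor.

Write $\mathcal I_m=M\cdot\mathcal I^\circ$, where $M$ is a monomial in the members created from now on. At the start $M=1$. The blow-up of a component $D$ of a center gives the new member the exponent $b(\delta_m(D)-1)$, where $\delta_m(D)$ is the generic value. Let $\rho$ be the largest order of $\mathcal I^\circ$ on $\Sigma^{(m)}$.

*Step 2.* Assume $\rho>0$, and put $\mathcal J=(\mathcal I^\circ)^b+\mathcal I_m^{\rho}$ and $n=b\rho$. The order of $\mathcal J$ is at most $n$ everywhere. It equals $n$ exactly at the points of $\Sigma^{(m)}$ where $\mathcal I^\circ$ has order $\rho$. The formation of $(\mathcal J,n)$ commutes with blow-ups in its singular locus. So a solution for $(\mathcal J,n)$ lowers $\rho$.

We check that Proposition 2.5 applies. Let $\operatorname{Spec}A\subset W$ be open, and let $\mathcal J^2=(g_1,\dots,g_r)$ on it. Let $A(T)$ be the localization of $A[T_1,\dots,T_r]$ at the polynomials whose coefficients generate $A$. Its maximal ideals are extended from $A$, and it has the same dimension as $A$. Put $g=\sum T_jg_j$ and $Y=V(g)$.

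Since $\partial g/\partial T_j=g_j$, at any point over $\xi\in W$ we have
$$2\operatorname{ord}_\xi\mathcal J\le\operatorname{ord}g\le2\operatorname{ord}_\xi\mathcal J+1.$$
The first inequality is an equality at the maximal ideals. Hence $Y$ has multiplicity at most $2n$, and its locus of multiplicity $2n$ is the preimage of $\operatorname{Sing}(\mathcal J,n)$.

After an admissible blow-up the multiplicity is still at most $2n$, and the strict transform is $\sum T_j(g_j/u^{2n})$. So the same conclusion holds there. Take for $X^*$ the disjoint union of the schemes $\operatorname{Spec}A(T)$ over a finite affine cover.

*Step 3.* Assume $\rho=0$, so that $\Sigma^{(m)}=\operatorname{Sing}(M,b)$. We use the combinatorial algorithm of [EV]. Consider the sets of members through a point whose exponents in $M$ have sum at least $b$. Prefer fewer members, then a larger sum, then the lexicographic order given by the ages of the members. Blow up the intersections which belong to the most preferred sets. This ends with empty locus [EV].

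Each step treats the extreme value of an invariant which is compatible with regular base change, so the sequence is functorial. The exponents of $M$ and the order of $\mathcal I^\circ$, divided by $b$, are computed from $\delta_m$. This gives the last assertion of (a). ∎

## 4 The elimination theorem and the strategy of its proof

**Theorem 4.1.** *Let $X$ be reduced of dimension at most three, with a boundary. Let $\nu\ne1$ be the lexicographically largest value of $H_X$. Assume that every $x\in X(\nu)$ with $\dim\mathcal O_{X,x}=3$ satisfies one of the following conditions.*

* *(a) $\bar e_x(X)\le2$ and $\operatorname{char}k(x)\ne2$.*
* *(b) $\bar e_x(X)=3$, and the multiplicity of $X$ at $x$ is invertible in $k(x)$.*

*Then the problem $\Sigma_i=X_i(\nu)$ has a functorial solution.*

**Theorems 0.1 to 0.3 follow from this.** A tame scheme satisfies the hypothesis. It stays tame under permissible blow-ups, by (1.3). Start with the empty boundary and apply Theorem 4.1 repeatedly. By (1.4) we reach a regular scheme. If a value $\nu$ does not occur after a regular base change, the corresponding centers become empty. This proves Theorems 0.1 and 0.2.

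For Theorem 0.3, start with the traces on $X$ of the components of $B$. Make $X$ regular in the same way, and then apply Proposition 3.1(b). Blow up $Z$ in the same centers. They are n.c. with $B_i$ by [CJS, 4.21]. The original members are never ordered and enter only through conditions at points. So it makes no difference if a base change splits one of them into disjoint pieces. ∎

We turn to the statements needed in case (b).

**Definition 4.2.** Let $\mathcal N$ be a subfamily of the boundary. A point $\xi\in X(\nu)$ is *adapted* to $\mathcal N$ if there are $u_1,\dots,u_d\in\mathfrak m_\xi$, with $d=\dim\mathcal O_{X,\xi}$, such that:

* their classes $U_1,\dots,U_d$ in degree one form a regular sequence in $\operatorname{gr}\mathcal O_{X,\xi}$;
* the members of $\mathcal N$ through $\xi$ are defined by distinct $u_j$.

Then $\mathcal O_{X,\xi}$ is Cohen–Macaulay, and its graded ring is free over $k(\xi)[U]$. We can write
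$$\nu=\sum_{\alpha=1}^ez^{w_\alpha},\qquad0=w_1<w_2\le\dots\le w_e\le e-1,$$
where $e$ is the multiplicity. As a basis we may take the standard monomials, for a term order, in linear forms complementary to the $U_j$. This set is closed under division. We put
$$K=2e.$$

**Lemma 4.3.** *Blow up a permissible center which is n.c. with $\mathcal N$, and add the exceptional divisor to $\mathcal N$. Then every point near to an adapted point is adapted.*

**Setup A.** $X$ has dimension at most three and carries a boundary with a subfamily $\mathcal N$. The value $\nu$ is the lexicographically largest one, $X(\nu)$ is nowhere dense, and all its points are adapted to $\mathcal N$. The integer $e$ is invertible at these points.

By Lemma 4.3 this setup persists along admissible sequences, as long as the stratum is non-empty. Here are the three key theorems.

**Theorem 4.4.** *In Setup A, let $E\in\mathcal N$, with transforms $E_i$. The problem $\Sigma_i=X_i(\nu)\cap E_i$ has a functorial solution.*

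**Theorem 4.5.** *In Setup A, let $\Delta\supset X(\nu)$ be an effective Cartier divisor. Assume that, at each $\xi\in X(\nu)$, it has an equation $t$ which is a monomial in the equations of members of $\mathcal N$, and that $\mathcal O_{X,\xi}/t$ contains a field. Transform $\Delta$ by $t\mapsto t/u^K$. Then the problem*
$$\Sigma_i=\{\xi\in X_i(\nu)\mid\operatorname{ord}_\xi\Delta_i\ge K\}$$
*has a functorial solution.*

The equation of $\Delta_i$ stays a monomial. At an adapted point its order is the sum of the exponents. So $\Sigma_i$ is closed.

**Theorem 4.6.** *Let $A_0\to A_1\to\cdots$ be the local rings at points $x_i\in X_i(\nu)$ which lie over each other in an infinite sequence of permissible blow-ups, where $\dim X_0\le3$. Assume that $A_0$ is Cohen–Macaulay and that the centers lie in the strata $X_i(\nu)$. Let $t\in A_0$ be a non-zero-divisor which vanishes on $X_0(\nu)$. Let $\varphi_i\in A_i$ be the product of the equations of the first $i$ exceptional divisors, pulled back to $A_i$. Then there is a $j$ such that $\varphi_i^K\notin t^jA_i$ for all $i$.*

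**Proof of Theorem 4.1.** By Proposition 2.6 we may work over $\operatorname{Spec}\mathcal O_{X,x}$, after an admissible sequence, and assume that the locus lies over $x$.

*Step 1.* If $\dim\mathcal O_{X,x}\le2$, we use Theorem 2.3(a).

In case (a) we use Theorem 2.3(b), and we have to check that the loci have dimension at most one. By (1.3), a point $\xi$ of a locus satisfies
$$\bar e_\xi\le2-\operatorname{trdeg}k(\xi)/k(x).$$
A near point above it raises the transcendence degree by at most $\max(\bar e_\xi-1,0)$. So the transcendence degree never exceeds one.

*Step 2.* In case (b), the tangent cone at $x$ becomes, over $\overline{k(x)}$, the product of $\mathbb A^3$ and an artinian scheme. So it is Cohen–Macaulay, and three linear forms defined over $k(x)$ are a system of parameters for it. Thus $x$ is adapted to the empty family.

Let $\mathcal N$ consist of all members created since the start of the construction of Theorem 4.1. By Lemma 4.3 we are in Setup A.

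Resolve and blow up the whole locus, and let $\Delta$ be the sum of the members created in doing so. The new locus is contained in $\Delta$. Let $p=\operatorname{char}k(x)$. If $p>0$, then $p$ lies in the ideals of these centers, because they lie over $x$. So it is divisible by the equation of each of these members. At a point of the locus these equations form a regular sequence. Hence their product $t$ divides $p$.

Therefore the total transform of $\Delta$ satisfies the hypothesis of Theorem 4.5, now and at all later stages.

*Step 3.* A *round* consists of two parts.

1. Apply Theorem 4.5 to the total transform of $\Delta$.
2. Apply Theorem 4.4, in order of age, to each member of $\mathcal N$ which exists at the end of the first part.

Let $\xi$ be a point of the stratum at the end of a round. Let $\varphi'$ and $\varphi''$ be the products, at $\xi$, of the equations of the exceptional divisors of the two parts.

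After the first part, $t/\varphi'^K$ is a unit times a product of fewer than $K$ equations of members of $\mathcal N$. The transforms of these members miss $\xi$. So each of these equations divides $\varphi''$. Consequently
$$t\ \text{ divides }\ (\varphi'\varphi'')^K\quad\text{at }\xi.$$

Repeat rounds as long as the stratum is non-empty, and suppose that this never stops. The strata form an inverse system of non-empty noetherian schemes with proper maps. So they contain a compatible sequence of points [CJS, 15.7]. After $j$ rounds, $t^j$ divides $\varphi_i^K$ at these points. This contradicts Theorem 4.6.

All steps are functorial, so Proposition 2.6 applies. ∎

## 5 Proof in the case $\bar e_x(X)=3$, I: adapted points and thick slices

**Proof of Lemma 4.3.** Let $A$ be the local ring at an adapted point of the center $D$, and let $I$ be the ideal of $D$.

The ring $\operatorname{gr}(A/I)$ is a polynomial ring, and its quotient by the $U_j$ is artinian. So the $u_j$ generate the maximal ideal of $A/I$. Since $D$ is n.c. with $\mathcal N$, we can renumber so that $u_{c+1},\dots,u_d$ are regular parameters of $A/I$ and include the equations of the members not containing $D$. After subtracting combinations of these, we may assume $u_1,\dots,u_c\in I$. No equation of a member has been changed.

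By (1.2), $\operatorname{gr}_IA\otimes k$ is free over $k[U_1,\dots,U_c]$. It has a basis of monomials in elements $y_j\in I$, of degrees $w_\alpha$, which is closed under division. By Nakayama's lemma and normal flatness,

**(5.1)** $\operatorname{gr}_IA$ is free over $(A/I)[U_1,\dots,U_c]$ on the same monomials.

Hence the exceptional divisor is finite and flat of degree $e$ over the regular scheme $\mathbb P^{c-1}_{A/I}$.

Let $\xi'$ be a near point, with local ring $A'$ of dimension $d'$ and with image $\omega\in\mathbb P^{c-1}_{A/I}$. We may assume $IA'=u_1A'$. Those of $u_2/u_1,\dots,u_c/u_1,u_{c+1},\dots,u_d$ which vanish at $\xi'$ are part of a regular system of parameters at $\omega$. Complete this system, lift it to $A'$, and add $u_1$. We get a system of parameters $u'$ of $A'$ which contains the equations of all members of $\mathcal N$ through $\xi'$.

The ring $A'/(u')$ is a local factor of the fibre algebra $F$ over $\omega$, and $\dim_{k(\omega)}F=e$. Since $A'$ has multiplicity $e$,
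$$e\le\ell(A'/(u'))\le e/[k(\xi'):k(\omega)].$$
So $F=A'/(u')$, with residue field $k(\omega)$.

Subtract from each $y_j/u_1$ its residue. The monomials in the translated elements still form a basis of $F$, because our set of monomials is closed under division. Hence $\ell(F/\mathfrak m_F^n)\le\#\{\alpha\mid w_\alpha<n\}$. With (1.5) we get, coefficientwise,
$$\nu/(1-z)^{d'}=P_{A'}\le P_F/(1-z)^{d'}\le\nu/(1-z)^{d'}.$$
So equality holds throughout. By (1.5) the classes of $u'$ form a regular sequence in $\operatorname{gr}A'$. ∎

**Proof of Theorem 4.4.** Cohen–Macaulay local rings of bounded dimension and multiplicity have only finitely many Hilbert functions ([ST], [RTV]). So we can choose $L$ with this property: for such a ring of dimension at most three and multiplicity at most $e$, the congruence $H\equiv\nu\bmod z^L$ implies $H=\nu$. Put
$$Y=L\cdot E,\qquad\mu=\nu\cdot(1+z+\dots+z^{L-1}).$$

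At an adapted point of $E$ we have $H_Y=\mu$. So there is an open neighbourhood $X^*$ of $X(\nu)\cap E$ on which $X$ is Cohen–Macaulay, $E$ is a Cartier divisor, $H_X\le\nu$ and $H_Y\le\mu$.

Consider an admissible sequence. By (5.1) the schemes $X_i^*$ stay Cohen–Macaulay. They have multiplicity at most $e$, by (1.3). Also by (5.1), the class of the equation of $E$ is a non-zero-divisor in $\operatorname{gr}_IA$. Hence the iterated blow-up of $Y$ is $Y_i=L\cdot E_i$.

By Lemma 4.3, $X_i(\nu)\cap E_i\subset Y_i(\mu)$. Conversely, let $\xi\in Y_i(\mu)$. The Hilbert functions of $X_i$ and $Y_i$ at $\xi$ agree in degrees less than $L$. So $H_{X_i}(\xi)\equiv\nu\bmod z^L$, and therefore $\xi\in X_i(\nu)$. Now apply Proposition 2.5. ∎

## 6 Proof in the case $\bar e_x(X)=3$, II: presentations modulo a divisor

In this section $X$ has dimension at most four, and $H_X$ is lexicographically at most $\nu=\sum z^{w_\alpha}$. For an effective Cartier divisor $\Delta$ we put
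$$\Sigma=\{\xi\in X(\nu)\mid\operatorname{ord}_\xi\Delta\ge K\}.$$

**Definition 6.1.** A *presentation* of $(X,\Delta)$ consists of:

* a regular scheme $W$ on which $e$ is invertible;
* an effective Cartier divisor $\Theta\subset W$;
* a finite morphism $q:\Delta\to\Theta$;
* a marked ideal $(\mathcal I,b)$ on $W$, with $b=K!$.

We require that $\Theta$ is covered by affine opens $\operatorname{Spec}S\subset W$ of the following kind. There is an affine open $\operatorname{Spec}O\subset X$, with equations $\theta\in S$ of $\Theta$ and $t\in O$ of $\Delta$, such that $q$ is given over $\operatorname{Spec}S$ by $\bar S=S/\theta\to\bar O=O/t$, and:

1. $\bar O$ is free over $\bar S$, with a basis $\varepsilon_1=1,\varepsilon_2,\dots,\varepsilon_e$. Each $\varepsilon_\alpha$ is a monomial of degree $w_\alpha$ in the basis elements $y_j$ of weight one.
2. $\operatorname{Tr}_{\bar O/\bar S}(y_j)=0$ for all $j$.
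3. Write $\varepsilon_\alpha\varepsilon_\beta=\sum_\gamma c_{\alpha\beta}^\gamma\varepsilon_\gamma$, with chosen lifts $c_{\alpha\beta}^\gamma\in S$ of *weight* $w_\alpha+w_\beta-w_\gamma$. Then $\mathcal I$ is generated by $\theta^{b/K}$ and by the powers $c^{b/w}$ of the structure constants $c$ of weight $w>0$.

Outside $\Theta$ the ideal $\mathcal I$ is the unit ideal. A member with equation $f\in O$ is *represented* by a member on $W$ whose equation lifts the coefficient of $\varepsilon_1$ in $f\bmod t$.

No morphism from $X$ to $W$ is assumed.

**Lemma 6.2.** *The set $\Sigma$ is closed, and $q$ induces an isomorphism of reduced schemes $\Sigma\to\operatorname{Sing}(\mathcal I,b)$. It preserves codimensions and the traces of represented members. At corresponding points $\xi$ and $\omega$ we have $\operatorname{ord}_\xi t\ge\operatorname{ord}_\omega\theta$, and $\operatorname{gr}O_\xi$ is free over $\operatorname{gr}S_\omega$ on the $\varepsilon_\alpha$.*

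**Proof.** Let $\xi\in\Delta$ and $\omega=q(\xi)$. The rings $O_\xi$ and $S_\omega$ have the same dimension $d$, and $O_\xi$ is Cohen–Macaulay. Let $\mathfrak m$, $\bar{\mathfrak m}$ and $\mathfrak n$ be the maximal ideals of $O_\xi$, $\bar O_\xi$ and $S_\omega$. Let $u_1,\dots,u_d\in O_\xi$ lift regular parameters of $S_\omega$. Put
$$F^n=\sum_\alpha\mathfrak n^{n-w_\alpha}\varepsilon_\alpha\subset\bar O_\omega,$$
where non-positive powers of an ideal mean the whole ring.

*Assume $\xi\in\Sigma$.* The ring $O_\xi/(u,t)$ has length at most $e$, and $t\in\mathfrak m^{e+1}$. So $\mathfrak m^e\subset(u)$ by Nakayama's lemma, and $t\in(u)$. Since $O_\xi$ has multiplicity $e$,
$$e\le\ell(O_\xi/(u))\le e/[k(\xi):k(\omega)].$$
Thus $\xi$ is the only point over $\omega$, and $k(\xi)=k(\omega)$. The trace of $y_j$ on the fibre is $e\,y_j(\xi)$, so $y_j(\xi)=0$. Hence $F^n\subset\bar{\mathfrak m}^n$.

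For $n\le K$ we obtain
$$\ell(O_\xi/\mathfrak m^n)=\ell(\bar O_\xi/\bar{\mathfrak m}^n)\le\ell(\bar O_\xi/F^n)=\sum_\alpha\ell\big(S_\omega/(\theta,\mathfrak n^{n-w_\alpha})\big)\le\sum_\alpha\ell(S_\omega/\mathfrak n^{n-w_\alpha}).$$
The two ends are equal, because $H_X(\xi)=\nu$. So $\theta\in\mathfrak n^K$, and $F^n=\bar{\mathfrak m}^n$ for $n\le K$. As $w_\alpha+w_\beta\le K$, we get $\varepsilon_\alpha\varepsilon_\beta\in F^{w_\alpha+w_\beta}$. This says that $\omega\in\operatorname{Sing}(\mathcal I,b)$.

*Assume $\omega\in\operatorname{Sing}(\mathcal I,b)$.* Then $F$ is a multiplicative filtration. So $F^1$ is the only maximal ideal over $\omega$, and $F^n=\bar{\mathfrak m}^n$ for all $n$. With $r=\operatorname{ord}_\omega\theta\ge K$, we get
$$P_{\bar O_\xi}=\nu\cdot(1-z^r)/(1-z)^d.$$
The series $P_{O_\xi}$ is coefficientwise at least this, and lexicographically at most $\nu/(1-z)^d$. So all three agree in degrees less than $r$, and $t\in\mathfrak m^r$.

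It follows that $\operatorname{gr}O_\xi/(U)$ has Hilbert series $\nu$ in degrees less than $r$. In particular it vanishes in degree $e$, hence in all higher degrees. So the $\varepsilon_\alpha$ generate $\operatorname{gr}O_\xi$ over $k(\omega)[U]$, the ideal $(u)$ is a reduction of $\mathfrak m$, and $t\in(u)$. Since $O_\xi$ is Cohen–Macaulay, its multiplicity is $\ell(O_\xi/(u))=e$. Therefore the $\varepsilon_\alpha$ are a basis, and $\xi\in\Sigma$.

Finally, the constants $c^1_{\alpha\beta}$ with $(\alpha,\beta)\ne(1,1)$ vanish on $\operatorname{Sing}(\mathcal I,b)$. So sending $\varepsilon_\alpha$ to $0$ for $\alpha>1$ defines a section of $q$ over this reduced scheme. Its image is $\Sigma$. ∎

**Lemma 6.3.** *Blow up $X$ and $W$ in a regular closed subscheme $D$ of $\Sigma\cong\operatorname{Sing}(\mathcal I,b)$. Transform $\Delta$ and $\Theta$ by subtracting $K$ times the exceptional divisor. Then the transformed data form a presentation. Transforms of represented members are represented by the transforms, and the exceptional divisors represent each other.*

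**Proof.** Shrink the charts so that $D$ is connected, with ideals $I\subset O$ and $\mathfrak p\subset S$. Then $I\bar O=(\mathfrak p,y)$, we have $\theta\in\mathfrak p^K$, and $c\in\mathfrak p^w$ for each structure constant $c$ of weight $w$. Also $t\in I^K$, since $I^K$ is primary by normal flatness.

The transforms of $\Theta$ and $\Delta$ are the schemes $\operatorname{Proj}$ of
$$\mathcal S=\bigoplus_n\mathfrak p^n/\theta\mathfrak p^{n-K}\qquad\text{and}\qquad\mathcal A=\bigoplus_nI^n/tI^{n-K}.$$
For $n\le K$ we have $\mathcal A_n\subset\bar O$. The Rees algebra of $\mathfrak p$ is its symmetric algebra, so $\mathfrak p\to\mathcal A_1$ extends to it. This map kills $\theta$ in degrees at most $K$, and therefore gives a canonical homomorphism $\mathcal S\to\mathcal A$.

The algebra $\mathcal A$ is generated by $\mathcal A_0$ and $\mathcal A_1$. The multiplication table holds in degrees at most $K$. So $\mathcal A$ is generated as an $\mathcal S$-module by the $\varepsilon_\alpha$, placed in the degrees $0,\dots,w_\alpha$. We obtain a finite morphism $q'$.

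Take $u\in\mathfrak p$ and a lift of it to $I$. Put
$$S'=S[\mathfrak p/u],\quad O'=O[I/u],\quad\theta'=\theta/u^K,\quad t'=t/u^K.$$
Then $O'/t'$ is generated over $S'/\theta'$ by the elements $\varepsilon'_\alpha=\varepsilon_\alpha/u^{w_\alpha}$. A structure constant $c$ of weight $w$ is replaced by $c/u^w$.

We show that the surjection $(S'/\theta')^e\to O'/t'$ is injective. It is so outside $u=0$. The ring $S'/\theta'$ has no embedded primes. So it remains to compare lengths at the generic point of the exceptional divisor of $W'$.

There $S'/\theta'$ has length $a=\operatorname{ord}_D\theta-K$. Apply Lemma 6.2 at the generic point of $D$. It shows that $u^a$ divides $t'$, and that $O'/u$ has length $e$ there. So $O'/t'$ has length at least $ea$, which proves injectivity.

The trace of $y_j/u$ is the sum of its diagonal structure constants. This is the old sum divided by $u$, so it lies in $\theta'S'$. Thus conditions 1 to 3 hold.

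Finally, let $f\equiv\sum f_\alpha\varepsilon_\alpha$ modulo $t$. Then $f\in I$ if and only if $f_1\in\mathfrak p$. In that case the first coefficient of $f/u$ is $f_1/u$. In any case the first coefficient of $f$ in the new basis is $f_1$. ∎

The next argument is Hironaka's trick [H2].

**Lemma 6.4.** *Let $\dim X\le3$, and let all members be represented. Let $m$ be the largest number of old members through a point of $\Sigma$. Then the function $\delta_m$ on $\Sigma^{(m)}$ does not depend on the presentation.*

**Proof.** Localize at $\xi\in\Sigma^{(m)}$, and multiply everything by $\mathbb A^1$. Blow up $(\xi,0)$. Then blow up, $k-1$ more times, the point where the strict transform of $\xi\times\mathbb A^1$ meets the last exceptional divisor. All these points lie in the locus.

On the side of $W$, the transform of $\mathcal I_m$ has order $bk(\delta_m(\xi)-1)$ along the last exceptional divisor. So this divisor can be blown up exactly $\lfloor k(\delta_m(\xi)-1)\rfloor$ times.

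By Lemmas 6.2 and 6.3 this number can be described on $X\times\mathbb A^1$ alone. It is the number of times that $\Sigma^{(m)}$ has a codimension one component over the $k$-th center, if we blow up this component each time. Now let $k$ tend to infinity. ∎

**Proof of Theorem 4.5.** We construct local solutions for Proposition 2.6. Let $\eta\in\Sigma_0$ and $A=\hat{\mathcal O}_{X,\eta}$. Choose $u_1,\dots,u_d$ as in Definition 4.2, with $t$ a monomial in them.

The complete ring $A/t$ contains a field, hence a coefficient field $k$. Put $S=k[[U_1,\dots,U_d]]$, let $\theta$ be the same monomial in the $U_j$, and map $U_j$ to $u_j$. The ring $\operatorname{gr}(A/t)=\operatorname{gr}A/(\theta)$ is free over $k[U]/\theta$, on monomials in the classes of some elements $y_j$. So $A/t$ is free over $S/\theta$ on the corresponding monomials.

Replace $y_j$ by $y_j-\operatorname{Tr}(y_j)/e$. This changes nothing modulo $(u)$. We obtain a presentation of $(\operatorname{Spec}A,\Delta)$. Represent all members, and carry the presentation along the blow-ups already made, by Lemma 6.3.

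Now apply Proposition 3.1(a). By Lemmas 6.2 and 6.3 it gives a solution over $\operatorname{Spec}A$. By Lemmas 6.2 and 6.4 this solution does not depend on the presentation. Its centers lie over $\eta$, so it descends to $\operatorname{Spec}\mathcal O_{X,\eta}$.

Let $\mathcal O_{X,\eta}\to\mathcal O_{X^*,\eta^*}$ be a regular local homomorphism of rings of the same dimension. The residue field extension is separable, so $k$ extends to a coefficient field $k^*$ of $A^*/t$. The presentation then pulls back along $k[[U]]\to k^*[[U]]$, which is a regular homomorphism [An]. So the local solutions are compatible. ∎

## 7 Proof in the case $\bar e_x(X)=3$, III: a bound for the exceptional divisors

We compare the given blow-ups with point blow-ups along a curve. This is close in spirit to the persistence of arcs studied over fields in [BEP]. For a proper ideal $J$ of a regular local ring $R$, put
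$$Q(R,J)=(1-z)^{\dim R}P_{R/J}.$$
By (1.3), $Q$ does not increase lexicographically under permissible blow-ups, and it is unchanged at near points.

**Lemma 7.1.** *Let $R\to R'$ be a local homomorphism of regular local rings, essentially of finite type. Then $Q(R',JR')\ge Q(R,J)$ lexicographically. If equality holds, the initial ideal of $JR'$ is generated by the image of the initial ideal of $J$.*

**Proof.** Write $R'$ as the quotient of a localization $R''$ of a polynomial ring over $R$ by part of a regular system of parameters. Passing to $R''$ changes neither $Q$ nor the generators of the initial ideal [CJS, 1.27]. Then apply (1.5) to each parameter. ∎

**Proof of Theorem 4.6.** Assume that for every $j$ there is an $i$ with $\varphi_i^K\in t^jA_i$. By (1.1) we may assume that $A=A_0$ is complete.

*Step 1: a prime outside the stratum.* The element $t$ is a non-zero-divisor in $\varinjlim A_i$. Choose a valuation ring $V_0$ dominating the quotient of this ring by a minimal prime, and put $V=V_0/\bigcap_jt^jV_0$. Every non-zero element of $V$ divides a power of $t$.

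Let $\mathfrak q$ be the kernel of $A\to V$, and put $C=A/\mathfrak q$. The centers lie in $V(t)$, and $t\notin\mathfrak q$. So the images of all $A_i$ in $V$ have the same fraction field as $C$. Moreover $H(\mathfrak q)<\nu$. Let $\kappa$ be the first degree in which these two series differ.

By the Cohen–Gabber theorem [ILO, Exposé VI, 2.1.1], $C$ is finite and generically étale over a regular local subring $C_0$. If the fraction field has characteristic zero, Cohen's structure theorem suffices.

For $r\le\kappa$ choose a set $Z_r\subset\mathfrak q^r$ which gives a basis of $\mathfrak q^rA_{\mathfrak q}/\mathfrak q^{r+1}A_{\mathfrak q}$. Choose $g\in A\setminus\mathfrak q$ such that
$$g\,\Omega_{C/C_0}=0\qquad\text{and}\qquad g\,\mathfrak q^r\subset(Z_r)+\mathfrak q^{r+1}\quad(r\le\kappa).$$
Let $g$ divide $t^c$ in $V$. Fix $j>Kc(\kappa+1)$, and fix $i$ with $\varphi_i^K\in t^jA_i$.

*Step 2: a curve.* Adjoin $t^c/g$ to the image of $A_i$ in $V$, and localize at the center of $V$. By excellence, this ring is dominated by a discrete valuation ring $V_1$ which is essentially of finite type over it and has the same fraction field. Its valuation $v$ satisfies
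$$M:=v(\varphi_i)>(\kappa+1)\,v(g).$$

Write $V_1$ as a quotient of a localization of a polynomial ring $C_0[T]$. This localization is regular, of some dimension $n+1$, and the kernel has $n$ generators $x_1,\dots,x_n$.

Let $\tilde A$ be the corresponding localization of $A[T]$, and let $\mathfrak a$ be the kernel of $\tilde A\to V_1$. Lift the $x_r$ to $\tilde A$, and let $s\in\tilde A$ lift a uniformizer. Since $\tilde A$ is Cohen–Macaulay,
$$\dim\tilde A=\dim A_{\mathfrak q}+n+1,\qquad P_{\tilde A}=\nu/(1-z)^{\dim\tilde A}.$$

Let $\tilde A_l$ be the $l$-th quadratic transform of $\tilde A$ along the regular curve $V(\mathfrak a)$. It is the localization of $\tilde A[\mathfrak a/s^l]$ at $(\mathfrak a_l,s)$, where $\mathfrak a_l=(\mathfrak a/s^l)$. We show that $P_{\tilde A_M}\ne P_{\tilde A}$, and then that $P_{\tilde A_M}=P_{\tilde A}$.

*Step 3: the two series differ.* We have $\mathfrak a/(\mathfrak q\tilde A+(x)+\mathfrak a^2)\cong\Omega_{C/C_0}\otimes_CV_1$, and this module is killed by $g$. So for $r\le\kappa$,
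$$g^{r+1}\mathfrak a^r\subset\sum_{h\le r}Z_h\cdot(x)^{r-h}+\mathfrak a^{r+1}.$$
Let $n_r$ be the coefficient of $z^r$ in $P_{A_{\mathfrak q}}/(1-z)^n$. Since $V_1$ is a discrete valuation ring, the $V_1$-module $s^M(\mathfrak a^r/\mathfrak a^{r+1})$ is generated by $n_r$ elements.

Division by $s^{Mr}$ maps $\mathfrak a^r/\mathfrak a^{r+1}$ onto $\mathfrak a_M^r/\mathfrak a_M^{r+1}$. It kills every class which is killed by $s^M$. So $\mathfrak a_M^r/\mathfrak a_M^{r+1}$ is generated by $n_r$ elements as well. The maximal ideal of $\tilde A_M$ is $(\mathfrak a_M,s)$. Hence, in degrees at most $\kappa$,
$$P_{\tilde A_M}\le P_{A_{\mathfrak q}}/(1-z)^{n+1}=H(\mathfrak q)/(1-z)^{\dim\tilde A}.$$
In degree $\kappa$ the right-hand side is smaller than $P_{\tilde A}$.

*Step 4: the two series agree.* Write $A=R/J$ with $R$ complete and regular. Blowing up $R$ in the same centers gives $A_r=R_r/J_r$. In the same way write $\tilde A_l=\tilde R_l/\tilde J_l$, and denote again by $\mathfrak a_l$ the kernel of $\tilde R_l\to V_1$. Put $Q=Q(R,J)$. Then $Q(R_r,J_r)=Q$ for all $r$.

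**Claim.** *For $r\le i$ and $l=v(\varphi_r)$ there is a local homomorphism $R_r\to\tilde R_l$, compatible with the maps to $V_1$, such that $J_r\tilde R_l=\tilde J_l$ and $Q(\tilde R_l,\tilde J_l)=Q$.*

This is clear for $r=0$. Assume it for some $r<i$. Let $I\subset R_r$ be the ideal of the next center $D$, and put $a=v(I)$. We may assume $a>0$.

By (1.2), $J_r$ has a standard base $(f_\alpha)$ with $f_\alpha\in I^{o_\alpha}$, where $o_\alpha$ is the order of $f_\alpha$. The ideal $J_{r+1}$ is generated by the elements $f_\alpha/u^{o_\alpha}$ [H1, Ch. III, Lemma 6].

We have $I\tilde R_l\subset(\mathfrak a_l,s^a)$, and therefore $I\tilde R_{l+a}=(s^a)$. This gives the homomorphism $R_{r+1}\to\tilde R_{l+a}$.

To treat the intermediate stages, let $R^\sharp$ be the localization of $R_r[\sigma,I/\sigma]$ at $(\mathfrak m,\sigma,I/\sigma)$, and put $J^\sharp=(f_\alpha/\sigma^{o_\alpha})$. This describes a point on the blow-up of $D\times0$ in $X_r\times\mathbb A^1$. The point lies on the strict transform of $D\times\mathbb A^1$. So it is a near point, by (1.1) and (1.3), and $Q(R^\sharp,J^\sharp)=Q$.

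The initial forms of the $f_\alpha/\sigma^{o_\alpha}$ are those of the $f_\alpha$, with the variables renamed. By comparing Hilbert series we see that they generate the initial ideal of $J^\sharp$. For $0<h<a$, sending $\sigma$ to $s^h$ defines a local homomorphism $R^\sharp\to\tilde R_{l+h}$.

We now prove by induction on $h\le a$ that $Q(\tilde R_{l+h},\tilde J_{l+h})=Q$. We also prove, for $h<a$, that the degree $o_\alpha$ forms of the elements $f_\alpha/s^{ho_\alpha}$ generate the initial ideal of $\tilde J_{l+h}$. For $h=0$ this follows from Lemma 7.1.

Assume it for $h-1$. Then the strict transform $\tilde J_{l+h}$ is generated by the elements $f_\alpha/s^{ho_\alpha}$. So it is the extension of $J^\sharp$ if $h<a$, and of $J_{r+1}$ if $h=a$. In both cases Lemma 7.1 gives $Q(\tilde R_{l+h},\tilde J_{l+h})\ge Q$. The opposite inequality holds by (1.3). So equality holds, and Lemma 7.1 gives the statement on the initial ideal. This proves the claim.

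For $r=i$ the claim gives $P_{\tilde A_M}=P_{\tilde A}$, contradicting Step 3. This proves Theorem 4.6, and with it Theorem 4.1. ∎

## References

[Ab] S. S. Abhyankar, *Resolution of singularities of embedded algebraic surfaces*, Academic Press, 1966.

[An] M. André, Localisation de la lissité formelle, Manuscripta Math. 13 (1974).

[BEP] A. Bravo, S. Encinas, B. Pascual-Escudero, Nash multiplicities and resolution invariants, arXiv:1510.09043.

[CJS] V. Cossart, U. Jannsen, S. Saito, Canonical embedded and non-embedded resolution of singularities for excellent two-dimensional schemes, arXiv:0905.2191v2. Published in expanded form as *Desingularization: invariants and strategy*, Lecture Notes in Math. 2270, Springer, 2020.

[CP1] V. Cossart, O. Piltant, Resolution of singularities of threefolds in positive characteristic I, J. Algebra 320 (2008).

[CP2] V. Cossart, O. Piltant, Resolution of singularities of threefolds in mixed characteristic: case of small multiplicity, RACSAM 108 (2014).

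[CP3] V. Cossart, O. Piltant, Resolution of singularities of arithmetical threefolds, J. Algebra 529 (2019).

[CPS] V. Cossart, O. Piltant, B. Schober, Principalization of ideals using desingularization, arXiv:2611.36073.

[Cu] S. D. Cutkosky, Resolution of singularities for 3-folds in positive characteristic, Amer. J. Math. 131 (2009).

[EV] S. Encinas, O. Villamayor, Good points and constructive resolution of singularities, Acta Math. 181 (1998).

[H1] H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964).

[H2] H. Hironaka, Idealistic exponents of singularity, in *Algebraic geometry*, Johns Hopkins Univ. Press, 1977.

[ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).

[Ko] J. Kollár, *Lectures on resolution of singularities*, Ann. of Math. Studies 166, 2007.

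[PS] A. Perry, S. Schreieder, Resolution of singularities in large characteristic, in *Report on the first Jane Street Math+AI Workshop*, arXiv:2612.50916.

[RTV] M. E. Rossi, N. V. Trung, G. Valla, Castelnuovo–Mumford regularity and extended degree, Trans. Amer. Math. Soc. 355 (2003).

[ST] V. Srinivas, V. Trivedi, On the Hilbert function of a Cohen–Macaulay local ring, J. Algebraic Geom. 6 (1997).

[Te] M. Temkin, Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case, Duke Math. J. 161 (2012).

[Ti] C. Tian, Resolution of singularities in positive characteristic: Frobenius–Hasse towers and exceptional-history descent, arXiv:2608.20066.

[Vi] O. Villamayor, Equimultiplicity, algebraic elimination, and blowing-up, Adv. Math. 262 (2014).
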